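\documentclass[12pt]{amsart}
\usepackage{amssymb,esint}

\newcommand{\G}{\mathbb{G}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\ep}{\varepsilon}
\newcommand{\ph}{\varphi}
\newcommand{\lan}{\langle}
\newcommand{\ran}{\rangle}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}

\newtheorem{teo}{Theorem}[section]
\newtheorem{lem}[teo]{Lemma}
\newtheorem{prop}[teo]{Proposition}
\theoremstyle{definition}
\newtheorem{defin}[teo]{Definition}
\newtheorem{rem}[teo]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Exceptional sets of h-convex functions]
{Exceptional sets for second order differentiability of h-convex functions in stratified groups}
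\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In every stratified group, each null $G_\delta$ set is exactly the set of points where some h-convex function fails to be twice h-differentiable. Consequently, a set lies in the exceptional set of an h-convex function if and only if it has measure zero. We also prove that second order differentiability of an h-convex function at a point is equivalent to its approximate versions, with an optimal rate.
\end{abstract}
\maketitle

\tableofcontents

\section{Introduction}

A function on an open subset $\Omega$ of a stratified group $\G$ is \emph{h-convex} if it is convex along the horizontal segments contained in $\Omega$. The systematic study of these functions began with Danielli, Garofalo and Nhieu \cite{DGN} and with Lu, Manfredi and Stroffolini \cite{LMS}. Our notation is collected in Section~\ref{s:basic}.

There are two natural ways to ask that such a function $u$ have second derivatives at $x\in\Omega$. It has a \emph{second order h-expansion} at $x$ if
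\[
u(xw)=P(w)+o(\|w\|^2)
\]
for a polynomial $P$ of homogeneous degree at most two. It is \emph{twice h-differentiable} at $x$ if it is h-differentiable there and, for some h-linear map $A:\G\to H_1$,
\[
\nabla_Hu(xw)=\nabla_Hu(x)+Aw+o(\|w\|)
\]
as $w\to0$ through the points where the left hand side exists. Magnani and Scienza \cite{MS}, extending a Euclidean result of Rockafellar \cite{Rock}, proved that the two properties are equivalent at every point, and they computed the relation between $P$ and $A$.

Their theorem attaches to $u$ a single \emph{exceptional set} $\Sigma(u)$, made of the points where both properties fail. It leaves open which sets arise in this way. One knows that $\Sigma(u)$ is null in $\R^n$, by Aleksandrov's theorem \cite{Alek}, and in groups of step two \cite{AM,GM,GT,DGNT,Mag}. Our aim is to show that in groups of any step $\Sigma(u)$ is null and that no stronger smallness property holds. We also consider the set $\Sigma_\infty(u)\subset\Sigma(u)$ of the points $x$ for which no $\xi\in H_1$ satisfies
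\[
u(xw)=u(x)+\lan\xi,w\ran+O(\|w\|^2).
\]
The following is our main result.

\begin{teo}[Exceptional sets]\label{t:main}
Let $\Omega$ be an open subset of a stratified group $\G$ and let $E\subset\Omega$.
\begin{enumerate}
\item There is an h-convex function $u$ on $\Omega$ with $E\subset\Sigma(u)$ if and only if $|E|=0$.
\item There is an h-convex function $u$ on $\Omega$ with $E=\Sigma_\infty(u)$ if and only if $E$ is a null $G_\delta$ set.
\item If $E$ is a null $G_\delta$ set, there is an h-convex $u\in C^1_H(\G)$ that is twice h-differentiable at every point outside $E$ and satisfies
\begin{equation}\label{e:blow}
\lim_{t\to0}\ \sum_{i=1}^m\frac{u(x\cdot te_i)+u(x\cdot(-te_i))-2u(x)}{t^2}=+\infty
\end{equation}
at every $x\in E$. In particular $\Sigma(u)=\Sigma_\infty(u)=E$. Given a nondecreasing $\omega:(0,\infty)\to(0,\infty)$ with $\omega(t)/t\to\infty$ as $t\to0$, we may also require that
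\begin{equation}\label{e:mod}
|\nabla_Hu(x)-\nabla_Hu(y)|\le d(x,y)+\omega(d(x,y))\quad\text{for all }x\ne y.
\end{equation}
\end{enumerate}
\end{teo}

It follows that all h-convex functions are twice h-differentiable $\mu$-almost everywhere, for a Radon measure $\mu$, precisely when $\mu$ is absolutely continuous. The modulus in \eqref{e:mod} is optimal, since \eqref{e:blow} rules out a Lipschitz gradient.

On the real line, statements of this kind go back to Zahorski \cite{Zah}, whose theorem describes the sets $\Sigma(u)$ as the null $G_{\delta\sigma}$ sets. In higher dimension we do not determine which null sets outside the class $G_\delta$ are equal to some $\Sigma(u)$. For first order differentiability of convex functions on $\R^n$, the analogues of (1) and (2) are due to Zaj\'\i\v cek \cite{Zaj} and Pavlica \cite{Pav}. Theorem~\ref{t:main} contrasts with the behaviour of real valued Lipschitz functions: in $\R^n$, $n\geq2$, and in groups of step two, there are null sets containing a point of differentiability of each of them \cite{Pre,DM,LPS}. A converse of Pansu's theorem for measures, rather than for sets, is proved in \cite{DMMPR}.

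In $\R^n$ the existence statement in (1) can be derived from the Monge--Amp\`ere equation. The convex solution of $\det D^2v=\one_U$ in a ball, with zero boundary values, satisfies $\Delta v\ge n$ on $U$ and $|v|\le C|U|^{1/n}$, and one adds such functions over small neighbourhoods $U$ of $E$. This argument depends on the Euclidean normal map, and it gives no information at the points outside $E$. To our knowledge, (2) and (3) are new also in $\R^n$ for $n\ge2$.

The first ingredient of the proof is a stronger, quantitative form of the theorem of \cite{MS}, which is the equivalence of (a) and (b) below.

\begin{teo}[Pointwise characterization]\label{t:point}
Let $u:\Omega\to\R$ be h-convex and let $x\in\Omega$. The following are equivalent.
\begin{enumerate}
\item[(a)] $u$ has a second order h-expansion at $x$.
\item[(b)] $u$ is twice h-differentiable at $x$.
\item[(c)] For some polynomial $P$ of homogeneous degree at most two, the functions $r^{-2}\big(u(x\delta_rw)-P(\delta_rw)\big)$ tend to zero in measure on $B_1$ as $r\to0$.
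\item[(d)] For some $\xi\in H_1$ and some h-linear map $A$, the maps $r^{-1}\big(\nabla_Hu(x\delta_rw)-\xi\big)$ tend to $Aw$ in measure on $B_1$ as $r\to0$.
\end{enumerate}
In this case $\nabla_HP=\xi+A$. Moreover, let $P$ be any polynomial of homogeneous degree at most two, let $0<p\le\infty$ and $B_{x,2r}\subset\Omega$, and set
\[
\cE=\frac1{r^2}\Big(\fint_{B_{2r}}|u(xw)-P(w)|^p\,dw\Big)^{1/p},\quad
\lambda=|\nabla^2_HP|,\quad \theta=\frac1{2+Q/p}.
\]
Then for all $w\in B_r$ and $\zeta\in\partial_Hu(xw)$ we have
\begin{equation}\label{e:rate}
|\zeta-\nabla_HP(w)|\le C(\G,p)\,r\,\big(\cE+\lambda^{1-\theta}\cE^\theta\big),
\end{equation}
and the exponent $\theta$ cannot be increased.
\end{teo}

Condition (c) can be verified almost everywhere, in any step, by the method of Calder\'on and Zygmund \cite{CZ}. We include this short argument in Proposition~\ref{p:ae}. The substance of Theorem~\ref{t:main} is the converse direction, which rests on the next result. Here $\cM$ is the maximal operator, $D^2_H\ph=(X_iX_j\ph)$, and $\nabla_H^2\ph$ is the symmetric part of this matrix.

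\begin{teo}[Almost convex corrections]\label{t:corr}
There is $C_2=C_2(\G)$ such that for every $\ep\in(0,1)$ there is $\eta>0$ with the following property. If $V$ is bounded and open, $K\subset V$ is compact and $\cM\one_K\le\eta$ outside $V$, then some $\ph\in C_c^\infty(V)$ satisfies
\[
|D^2_H\ph|\le C_2\ \text{ on }\G,\qquad \nabla^2_H\ph\ge-\ep I\ \text{ on }\G,\qquad \Delta_H\ph\ge1\ \text{ on }K.
\]
\end{teo}

The proof has two parts. First we obtain, by duality, a perturbation with bounded Hessian whose sub-Laplacian is at least one on $K$. The dual inequality combines positivity with a weak type estimate, an idea of De Philippis and Rindler \cite{DPR} that was carried over to stratified groups in \cite{DMMPR,DGMV}. Lifting to a free group, in the spirit of \cite{RS}, makes the bound independent of the scalar product on $H_1$. In the second part we choose this scalar product according to the Hessian already obtained. Each perturbation then multiplies a suitable determinant by a fixed factor and preserves h-convexity.

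Finally, we superpose the functions of Theorem~\ref{t:corr} so that their sub-Laplacian becomes an $A_1$ weight. This gives control of their sums at every point outside $E$.

\section{Basic notions}\label{s:basic}

We identify $\G$ with its Lie algebra $H_1\oplus\cdots\oplus H_\iota$, equipped with a scalar product for which the layers are orthogonal. The dilations are $\delta_r$ and the projection onto $H_1$ is $\pi_1$. We fix an orthonormal basis $e_1,\dots,e_m$ of $H_1$, with left invariant vector fields $X_1,\dots,X_m$. We assume $m\ge2$, the case $\G=\R$ being classical.

Let $d$ be the Carnot--Carath\'eodory distance, $\|w\|=d(0,w)$, $B_{x,r}$ the open ball and $B_r=B_{0,r}$. The Haar measure is bi-invariant, and we normalize it so that $|B_{x,r}|=r^Q$, where $Q$ is the homogeneous dimension. Unless otherwise stated, $C$ denotes a constant depending only on the group. We refer to \cite{FS,BLU} for background.

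We write $\nabla_H=(X_1,\dots,X_m)$ and $\Delta_H=\sum X_i^2$. Matrices carry the Hilbert--Schmidt norm, and $N^s$, $N^a$ are the symmetric and antisymmetric parts of $N$. The function
\[
q(x)=\tfrac12|\pi_1x|^2
\]
satisfies $D^2_Hq=I$. We set $\|\ph\|_{C^1_H(U)}=\sup_U|\ph|+\sup_U|\nabla_H\ph|$, and omit $U$ when $U=\G$. Every point of an open set $V$ is within distance $|V|^{1/Q}$ of its complement. Hence
\begin{equation}\label{e:small}
\|\ph\|_{C^1_H}\le2|V|^{1/Q}\sup|D^2_H\ph|\qquad\text{if }\ph\in C_c^\infty(V),\ |V|\le1.
\end{equation}

A linear map on $\G$ is \emph{h-linear} if it factors through $\pi_1$. A function $u$ is \emph{h-differentiable} at $x$ if $u(xw)=u(x)+\lan\xi,w\ran+o(\|w\|)$ for some $\xi\in H_1$, which is then $\nabla_Hu(x)$. As in \cite{MS}, h-convex functions are assumed to be measurable. They are then locally Lipschitz \cite{Ric}, hence almost everywhere h-differentiable \cite{Pan}. A smooth function is h-convex exactly when $\nabla^2_Hu\ge0$. For every h-convex $u$, the distribution $\Delta_Hu$ is a nonnegative Radon measure \cite{DGN,LMS}.

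The \emph{h-subdifferential} $\partial_Hu(x)$ is the set of $\zeta\in H_1$ such that $u(xh)\ge u(x)+\lan\zeta,h\ran$ whenever $h\in H_1$ and the horizontal segment from $x$ to $xh$ lies in $\Omega$. We use the following first order facts from \cite{MS}.

\begin{prop}\label{p:sub}
If $u$ is h-convex, then $\partial_Hu$ has nonempty values, is locally bounded and has closed graph. The set $\partial_Hu(x)$ is a singleton if and only if $u$ is h-differentiable at $x$, and then it equals $\{\nabla_Hu(x)\}$.
\end{prop}

Suppose that $Q\ge3$. By \cite{Fol}, $-\Delta_H$ has a positive fundamental solution $\Gamma$ that is smooth off the origin, homogeneous of degree $2-Q$ and satisfies $\Gamma(y^{-1})=\Gamma(y)$. We write $\mu*\Gamma(x)=\int\Gamma(y^{-1}x)\,d\mu(y)$. The theory of singular integrals on homogeneous groups \cite{KV,Fol,Ste} gives two facts.
\begin{itemize}
\item[(S1)] The operators $g\mapsto(X_jX_ig)*\Gamma$ are of weak type $(1,1)$.
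\item[(S2)] If $\mu$ is a finite measure, the integrals $\int_{d(x,y)>r}(X_iX_j\Gamma)(y^{-1}x)\,d\mu(y)$ converge as $r\to0$ for almost every $x$. They converge for every $x$ if $\mu$ has a density in $C_c^\infty(\G)$.
\end{itemize}
As usual, the first assertion in (S2) follows from the weak type estimate for the maximal truncated operator. Indeed, sums of smooth measures and of measures supported on compact null sets are dense in total variation.

Nonnegative $\Delta_H$-harmonic functions satisfy Harnack's inequality on compact subsets of connected open sets \cite{BLU}. There is also a nonnegative $k\in C_c^\infty(B_1)$ such that
\begin{equation}\label{e:mean}
g(y)=\int g(yz)k(z)\,dz\qquad\text{if }\Delta_Hg=0\text{ in }B_{y,1}.
\end{equation}
To see this, let $F$ be smooth and convex, equal to zero on a long interval $(-\infty,a]$ and of slope one near $+\infty$. Then $F(\Gamma)$ has compact support in $B_1$, and its sub-Laplacian is $k=F''(\Gamma)|\nabla_H\Gamma|^2$ minus the Dirac mass at the origin.

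The maximal operator $\cM f(x)=\sup_r\fint_{B_{x,r}}|f|$ is of weak type $(1,1)$. If $\chi\in C_c(\G)$, then $\cM\chi\ge|\chi|$, and $\cM\chi$ is continuous and vanishes at infinity. Summing the Poincar\'e inequality \cite{Jer} over dyadic balls gives, for smooth $g$,
\begin{equation}\label{e:poinc}
\fint_{B_{x,r}}|g-g(x)|\le Cr\,\cM(|\nabla_Hg|)(x).
\end{equation}
The next estimate is standard in the theory of $A_1$ weights, compare \cite{CR}.

\begin{lem}\label{l:max}
There is $C_0$ such that $\cM\one_{\{\cM\chi\ge t\}}\le C_0\,t^{-1}\cM\chi$ for all $\chi\in C_c(\G)$ and $t>0$.
\end{lem}

\begin{proof}
Fix $B_{x,r}$. We may assume that $2^Q\cM\chi(x)<t$. If $y\in B_{x,r}$ and $s\ge r$, the average of $|\chi|$ on $B_{y,s}$ is at most $2^Q\cM\chi(x)$. Hence $B_{x,r}\cap\{\cM\chi\ge t\}$ is contained in $\{\cM(\chi\one_{B_{x,2r}})\ge t\}$, which has measure at most $Ct^{-1}r^Q\cM\chi(x)$.
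\end{proof}

\section{An estimate for the h-subdifferential}

The known Lipschitz estimate for h-convex functions \cite{DGN,LMS} is in terms of an integral norm. We need a version whose hypothesis only involves the measure of a level set.

\begin{lem}\label{l:lip}
There are $\ep_0>0$ and $C$ with the following property. Let $g$ be h-convex in $B_{y,\rho}$ and let $t>0$. If one of the sets
\[
B_{y,\rho}\cap\{|g|>t\rho\},\qquad B_{y,\rho}\cap\{|\nabla_Hg|>t\}
\]
has measure at most $\ep_0\rho^Q$, then $|\zeta|\le Ct$ for all $\zeta\in\partial_Hg(y)$.
\end{lem}

\begin{proof}
For some $n$, the polynomial map $(h_1,\dots,h_n)\mapsto h_1\cdots h_n$ from $H_1^n$ to $\G$ is onto \cite[Lemma~1.40]{FS}. By Sard's theorem it has a regular point, so it is a submersion outside a null set. Let $h_1,\dots,h_{n+1}$ be independent and uniformly distributed in the unit ball of $H_1$, and let $y_j=h_1\cdots h_j$. The laws of $y_n$ and $y_{n+1}$ are then absolutely continuous.

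After translating and dilating we may assume $y=0$ and $\rho=n+2$. Let $s(z)=\max\{|\zeta|:\zeta\in\partial_Hg(z)\}$, which is upper semicontinuous by Proposition~\ref{p:sub}. Fix $z\in B_{n+1}$ and $\zeta\in\partial_Hg(z)$ with $|\zeta|=s(z)$. A random $h$ in the unit ball satisfies $\lan\zeta,h\ran\ge|\zeta|/2$ with probability at least $c=c(m)>0$. For such $h$ and any $\zeta'\in\partial_Hg(zh)$,
\[
s(zh)\ge\lan\zeta',h\ran\ge g(zh)-g(z)\ge s(z)/2.
\]
By iteration, with probability at least $c^{n+1}$ we have both
\[
s(y_n)\ge2^{-n}s(0)\qquad\text{and}\qquad g(y_{n+1})-g(y_n)\ge2^{-n-1}s(0).
\]
Add to the small set in the statement the null set where $g$ is not h-differentiable. If $\ep_0$ is small, the probability that $y_n$ or $y_{n+1}$ belongs to the resulting set is less than $c^{n+1}$. Therefore $s(0)\le2^{n+2}(n+2)t$ in the first case and $s(0)\le2^nt$ in the second.
\end{proof}

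\section{Second order differentiability}

\begin{proof}[Proof of Theorem~\ref{t:point}]
We may take $x=0$. Let $P$ have homogeneous degree at most two and let $\lambda=|\nabla_H^2P|$. For fixed $y$, the function
\[
g(z)=u(z)-P(z)+\lambda q(y^{-1}z)
\]
is h-convex, and $\zeta-\nabla_HP(y)\in\partial_Hg(y)$ whenever $\zeta\in\partial_Hu(y)$. Since $q(y^{-1}z)\le\rho^2$ on $B_{y,\rho}$, Lemma~\ref{l:lip} gives the following implication. If $0<\rho\le r$, $\sigma>0$ and
\begin{equation}\label{e:hyp}
|B_{2r}\cap\{|u-P|>\sigma\}|\le\ep_0\rho^Q,
\end{equation}
then
\begin{equation}\label{e:con}
|\zeta-\nabla_HP(y)|\le C(\sigma/\rho+\lambda\rho)\quad\text{for all }y\in B_r,\ \zeta\in\partial_Hu(y).
\end{equation}

Clearly (a) implies (c) and (b) implies (d). Assume (c). For each $\tau\in(0,1)$, condition \eqref{e:hyp} holds with $\rho=\tau r$ and $\sigma=\rho^2$ when $r$ is small. So the left hand side of \eqref{e:con} is $o(r)$, uniformly in $y$ and $\zeta$. In particular $\partial_Hu(0)=\{\nabla_HP(0)\}$, and $u$ is h-differentiable at $0$. Thus (b) holds with $A=\nabla_HP-\nabla_HP(0)$.

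Assume (d). The h-convex functions
\[
u_r(w)=r^{-2}\big(u(\delta_rw)-u(0)-r\lan\xi,w\ran\big)
\]
vanish at the origin and, by scaling, $\nabla_Hu_r\to A$ in measure on every ball. By Lemma~\ref{l:lip} these gradients are uniformly bounded on each ball for small $r$. So $(u_r)$ is precompact for locally uniform convergence as $r\to0$, and every limit $P_2$ satisfies $P_2(0)=0$ and $\nabla_HP_2=A$. These conditions determine $P_2$, hence $u_r\to P_2$ and $P_2$ is homogeneous of degree two. It is smooth because $\Delta_HP_2$ is constant, so it is a polynomial. This proves (a), with $\nabla_HP=\xi+A$.

To prove \eqref{e:rate} we may assume $\cE>0$. By Chebyshev's inequality, \eqref{e:hyp} holds with $\rho=\tau r$ and $\sigma=C(\G,p)\,r^2\cE\tau^{-Q/p}$, for any $\tau\in(0,1]$. The right hand side of \eqref{e:con} is then at most $C(\G,p)\,r(\cE\tau^{-1-Q/p}+\lambda\tau)$. It remains to choose $\tau=\min\{1,(\cE/\lambda)^\theta\}$.

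For the optimality, take $\ph\in C_c^\infty(B_1)$ with $|D^2_H\ph|\le1$ and $\nabla_H\ph(0)\ne0$. Let $r_j=10^{-j}$, $\rho_j=r_j/(4j)$ and $\|x_j\|=r_j/2$. The balls $B_{x_j,\rho_j}$ are disjoint, so
\[
u(w)=q(w)+\sum_{j\ge1}\rho_j^2\,\ph\big(\delta_{1/\rho_j}(x_j^{-1}w)\big)
\]
is h-convex. For $x=0$, $P=q$ and $r=r_j$, we have $\cE\le C(\G,p)j^{-1/\theta}$, while $|\nabla_Hu(x_j)-\nabla_HP(x_j)|=|\nabla_H\ph(0)|\,r_j/(4j)$.
\end{proof}

\begin{prop}\label{p:ae}
If $u$ is h-convex, then $|\Sigma(u)|=0$.
\end{prop}

\begin{proof}
If $Q=2$, this is Aleksandrov's theorem in the plane. Let $Q\ge3$, and let $\mu$ be the restriction of $\Delta_Hu$ to a ball $B\Subset\Omega$. Then $u+\mu*\Gamma$ is $\Delta_H$-harmonic in $B$, hence smooth.

At almost every $x\in B$ the integrals in (S2) converge and $|\mu-c\,dy|(B_{x,r})=o(r^Q)$ for some $c\in\R$. Translate such a point to the origin. Let $\nu=\mu-c\chi\,dy$, where $\chi\in C_c^\infty(\G)$ equals one near the origin. Since $\chi*\Gamma$ is smooth, condition (c) for $u$ will follow once we find $P$ with
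\begin{equation}\label{e:L1}
\fint_{B_r}|\nu*\Gamma-P|=o(r^2).
\end{equation}

For $w\in B_r$ and $\|y\|>2r$, the stratified Taylor formula \cite{FS} and homogeneity give
\[
\Gamma(y^{-1}w)=T_0(y,w)+T_1(y,w)+T_2(y,w)+O(r^3\|y\|^{-Q-1}).
\]
Here $T_j(y,\cdot)$ is a $j$-homogeneous polynomial, whose coefficients are fixed linear combinations of the horizontal derivatives of order $j$ of $\Gamma$ at $y^{-1}$. Put $P_r=\int_{\|y\|>2r}(T_0+T_1+T_2)(y,\cdot)\,d\nu(y)$. From $|\nu|(B_r)=o(r^Q)$ we get
\[
\int_{\|y\|>2r}\frac{d|\nu|}{\|y\|^{Q+1}}=o(r^{-1}),\qquad
\int_{\|y\|\le2r}\frac{d|\nu|}{\|y\|^{Q-2+j}}=o(r^{2-j})\quad(j=0,1).
\]
The second estimate, together with (S2) for the term $T_2$, shows that $P_r$ converges to a polynomial $P$ and that $\sup_{B_r}|P_r-P|=o(r^2)$. The first one shows that $\int_{\|y\|>2r}\Gamma(y^{-1}w)\,d\nu(y)=P_r(w)+o(r^2)$ uniformly on $B_r$. Finally,
\[
\int_{B_r}\int_{\|y\|\le2r}\Gamma(y^{-1}w)\,d|\nu|(y)\,dw\le Cr^2|\nu|(B_{3r})=o(r^{Q+2}).
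\]
This proves \eqref{e:L1}, and Theorem~\ref{t:point} applies.
\end{proof}

\section{Almost convex corrections}

We start with a weak Harnack inequality for equations with $L^1$ data.

\begin{lem}\label{l:harn}
Assume $Q\ge3$. Let $f\ge0$, $\sigma$ and $b=(b_{ij})$ be smooth on $\G$, with
\[
\Delta_Hf=\sum_{i,j}X_jX_ib_{ij}+\sigma.
\]
If $|B_1\cap\{f=0\}|\ge1/2$, then $\int_{B_1}f\le C\int_{B_5}(|b|+|\sigma|)$.
\end{lem}

\begin{proof}
Let $\beta=\int_{B_5}(|b|+|\sigma|)$. Take $\chi\in C_c^\infty(B_5)$ with $0\le\chi\le1$ and $\chi=1$ on $B_4$, and set
\[
v=-\Big(\sum X_jX_i(\chi b_{ij})+\chi\sigma\Big)*\Gamma.
\]
Then $g=f-v$ is $\Delta_H$-harmonic in $B_4$. By (S1) and the local integrability of $\Gamma$, we have $|B_1\cap\{|v|>t\}|\le C\beta/t$. Hence there is $y_0\in B_1$ with $f(y_0)=0$ and $|v(y_0)|\le C\beta$, so that $g(y_0)\le C\beta$.

For a test function $\zeta$,
\begin{equation}\label{e:test}
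\Big|\int v\zeta\Big|=\Big|\int\chi\Big(\sum b_{ij}X_iX_j(\zeta*\Gamma)+\sigma\,(\zeta*\Gamma)\Big)\Big|\le C_\zeta\,\beta,
\end{equation}
and $C_\zeta$ is uniformly bounded for $\zeta=k(y^{-1}\,\cdot\,)$, $y\in B_3$. Since $f\ge0$ and $k\ge0$, formula \eqref{e:mean} yields $g\ge-C\beta$ on $B_3$. Harnack's inequality for $g+C\beta$, together with the bound at $y_0$, gives $g\le C'\beta$ on $B_2$. Choose $\zeta\in C_c^\infty(B_2)$ with $\zeta\ge\one_{B_1}$. Then $\int_{B_1}f\le\int g\zeta+\int v\zeta\le C''\beta$ by \eqref{e:test}.
\end{proof}

In the next lemma it is essential that $C_1$ does not depend on $S$.

\begin{lem}\label{l:step}
There is $C_1=C_1(m,\iota)\ge1$ with the following property. For every positive definite symmetric matrix $S$ and every $\ep>0$ there is $\eta>0$ such that, if $K$ is compact and $|K|\le\eta$, then some $\psi\in C^\infty(\G)$ satisfies $\|\psi\|_{C^1_H}\le\ep$ and $D^2_H\psi=S^{1/2}NS^{1/2}$, where
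\[
|N|\le C_1\ \text{ on }\G,\qquad \tr N\ge1\ \text{ on }K.
\]
\end{lem}

\begin{proof}
Let $Z_i=\sum_j(S^{-1/2})_{ij}X_j$, so that $N=(Z_iZ_j\psi)$. Let $\F$ be the free stratified group of step $\max\{\iota,2\}$ with generators $Y_1,\dots,Y_m$. Its homogeneous dimension is at least four. For $r>0$ to be chosen, let $\Pi:\F\to\G$ be the homomorphism sending $Y_i$ to $rZ_i$. In exponential coordinates $\Pi$ is linear and onto, so it maps the Haar measure on the unit ball $B_1^\F$ to an absolutely continuous measure. Hence there is $\eta>0$ such that $|O|<2\eta$ implies
\[
|\{y\in B_1^\F: x\Pi(y)\in O\}|\le1/2\qquad\text{for all }x\in\G.
\]

Given $K$ with $|K|\le\eta$, fix an open set $O\supset K$ with $|O|<2\eta$. For $0\le f\in C_c^\infty(O)$ and a matrix field $b\in C_c^\infty(\G)$, put
\[
\sigma(f,b)=\sum_iZ_i^2f-\sum_{i,j}Z_jZ_ib_{ij}.
\]
Apply Lemma~\ref{l:harn} on $\F$ to the compositions of $f$, $b$ and $r^2\sigma(f,b)$ with $y\mapsto x\Pi(y)$. Integrating in $x\in\G$ and using the right invariance of the Haar measure, we find
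\begin{equation}\label{e:dual}
\int f\le C_1\|b\|_{L^1}+C_1r^2\|\sigma(f,b)\|_{L^1},
\end{equation}
where $C_1\ge1$ depends only on $\F$.

For $g\in L^1(\G)$ define
\[
\mathsf p(g)=\inf_{f,b}\Big\{C_1r^2\|g+\sigma(f,b)\|_{L^1}+C_1\|b\|_{L^1}-\int f\Big\}.
\]
By \eqref{e:dual} we have $|\mathsf p(g)|\le C_1r^2\|g\|_{L^1}$, and $\mathsf p$ is sublinear. The Hahn--Banach theorem gives $\psi_0$ with $\|\psi_0\|_{L^\infty}\le C_1r^2$ and $\int\psi_0g\le\mathsf p(g)$ for all $g$. Taking $g=-\sigma(f,b)$, we obtain
\[
\int\psi_0\,\sigma(f,b)\ge\int f-C_1\|b\|_{L^1}.
\]
The choice $f=0$ shows that the distributional matrix $(Z_iZ_j\psi_0)$ is in $L^\infty$, with norm at most $C_1$. The choice $b=0$ shows that its trace is at least one almost everywhere in $O$.

Let $\psi(x)=\int\zeta(z)\psi_0(z^{-1}x)\,dz$, where $\zeta$ is a mollifier such that $z^{-1}K\subset O$ for all $z$ in its support. This operation commutes with the fields $Z_i$, so $N$ has the required properties. Moreover $|\psi|\le C_1r^2$ and $|Z_i^2\psi|\le C_1$. Interpolation along the integral curves of $Z_i$ gives $|Z_i\psi|\le2C_1r$. It suffices to choose $r$ small in terms of $S$ and $\ep$.
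\end{proof}

Set $\Lambda=1+2mC_1$ and consider the following sets of $m\times m$ matrices:
\begin{gather*}
\cC=\{M: M^s\ge0,\ |M|\le\Lambda\tr M\},\\
\cD=\{M\in\cC:\tr M\le2\},\qquad \cT=\{M\in\cD:\tr M\ge1\}.
\end{gather*}
The set $\cC$ is a closed convex cone containing all nonnegative symmetric matrices. The sets $\cD$ and $\cT$ are compact and convex.

\begin{defin}
Let $K$ be compact and let $W$ be a matrix field on an open set $U$. A function $\ph\in C^\infty(U)$ is an \emph{$\ep$-correction of $W$ for $K$ on $U$} if
\[
\dist(W+D^2_H\ph,\cD)\le\ep\ \text{ on }U,\qquad \dist(W+D^2_H\ph,\cT)\le\ep\ \text{ on }K\cap U.
\]
A matrix $M\in\cD$ is \emph{admissible} if for every $\ep>0$ there is $\eta>0$ such that, for every compact $K$ with $|K|\le\eta$, the constant field $M$ has an $\ep$-correction $\ph$ for $K$ on $\G$ with $\|\ph\|_{C^1_H}\le\ep$.
\end{defin}

Every matrix in $\cT$ is admissible, with $\ph=0$. Corrections can be glued because $\cD$ and $\cT$ are convex. Indeed, if $\ph=\sum\chi_i\ph_i$, then
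\begin{equation}\label{e:glue}
W+D^2_H\ph=\sum\chi_i\,(W+D^2_H\ph_i)+\Big(1-\sum\chi_i\Big)W+\mathrm{Err},
\end{equation}
where $|\mathrm{Err}|\le\sum\big(|D^2_H\chi_i||\ph_i|+2|\nabla_H\chi_i||\nabla_H\ph_i|\big)$.

\begin{lem}\label{l:glue}
For every $M\in\cD$ and $\ep>0$ there is $\eta\in(0,1)$ with the following property. Let $V$ be bounded and open, and let $K\subset V$ be compact, with $\cM\one_K\le\eta$ outside $V$. Let $\psi\in C^\infty(V)$ be such that $M+D^2_H\psi(x)$ is admissible for every $x\in V$. Then $M+D^2_H\psi$ has an $\ep$-correction $\ph\in C_c^\infty(V)$ for $K$ on $V$.
\end{lem}

\begin{proof}
\emph{Step 1.} Let $\cF$ be the family of all $\psi\in C^\infty(B_3)$ such that $M+D^2_H\psi$ takes admissible values. We claim that for every $\ep'>0$ there is $\eta'>0$ with this property: if $\psi\in\cF$ and $K$ is compact with $|K|\le\eta'$, then $M+D^2_H\psi$ has an $\ep/2$-correction $\ph$ for $K$ on $B_1$ with $\|\ph\|_{C^1_H(B_1)}\le\ep'$.

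First let $\psi$ be fixed. Cover $\overline{B_1}$ by finitely many open sets, on each of which $M+D^2_H\psi$ is within $\ep/4$ of an admissible matrix $M_i$. Let $(\chi_i)$ be a subordinate partition of unity. Given $\ep''>0$, if $|K|$ is small enough, each $M_i$ has an $\ep''$-correction $\ph_i$ with $\|\ph_i\|_{C^1_H}\le\ep''$. By \eqref{e:glue}, the function $\sum\chi_i\ph_i$ has the required properties when $\ep''$ is small. This proves the claim with $\eta'$ depending on $\psi$.

To remove this dependence, subtract a constant and an h-linear function, so that $\psi(0)=0$ and $\nabla_H\psi(0)=0$. Since $|D^2_H\psi|\le\diam\cD$ on $B_3$, the Arzel\`a--Ascoli theorem shows that the normalized elements of $\cF$ form a totally bounded set for the norm of $C^1_H(B_1)$. Choose among them a finite $\ep'/2$-net $\psi_1,\dots,\psi_n$. If $|K|$ is small enough, each $M+D^2_H\psi_j$ has an $\ep/2$-correction $\ph_j$ of norm at most $\ep'/2$. When $\psi$ is within $\ep'/2$ of $\psi_j$, we take $\ph=\psi_j-\psi+\ph_j$. The claim follows.

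\emph{Step 2.} Take a Whitney covering of $V$ by balls $B^i=B_{x_i,r_i}$, with $r_i=d(x_i,V^c)/4$, which is locally finite in $V$ and has bounded overlap. Let $\chi_i\in C_c^\infty(B^i)$ be an associated partition of unity, with $|\nabla_H\chi_i|\le C/r_i$ and $|D^2_H\chi_i|\le C/r_i^2$.

The closure of $B^i$ lies in a ball of radius $6r_i$ centred outside $V$. Hence $|K\cap\overline{B^i}|\le6^Q\eta\,r_i^Q$. If $6^Q\eta\le\eta'$, we can apply Step 1 to the function $r_i^{-2}\psi(x_i\delta_{r_i}\,\cdot\,)$ and to the rescaled copy of $K\cap\overline{B^i}$. Scaling back, we get an $\ep/2$-correction $\ph_i$ of $M+D^2_H\psi$ for $K$ on $B^i$, with
\[
|\ph_i|\le\ep'r_i^2,\qquad|\nabla_H\ph_i|\le\ep'r_i.
\]
Let $\ph=\sum\chi_i\ph_i$, the sum running over the finitely many $i$ for which $B^i$ meets $K$. For this sum we have $\sum\chi_i\le1$, with equality on $K$, and the error in \eqref{e:glue} is at most $C\ep'$. As $M+D^2_H\psi$ takes values in $\cD$, the function $\ph$ is an $\ep$-correction provided that $C\ep'\le\ep/2$.
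\end{proof}

\begin{prop}\label{p:adm}
The matrix $tI$ is admissible for every $0<t\le2/m$.
\end{prop}

\begin{proof}
For $M\in\cD$ define
\[
\kappa(M)=\max\{\det S: S\text{ symmetric},\ S\ge0,\ M-S\in\cC\}.
\]
Any such $S$ has $\tr S\le\tr M$, so the maximum exists and $\kappa$ is bounded. Since $\kappa(tI)>0$, it suffices to prove that $\kappa$ vanishes on the matrices of $\cD$ that are not admissible. Suppose instead that its supremum $\kappa^*$ over these matrices is positive. Set
\[
\gamma=\frac1{16C_1^2},\qquad\tau=\frac1{2m}.
\]
Choose $M\in\cD$, not admissible, with $e^{\gamma/4}\kappa(M)>\kappa^*$, and let $S$ realize $\kappa(M)$. Then $S$ is positive definite, and $\tr S\le\tr M<1$ because $M\notin\cT$.

Let $N$ be a matrix with $|N|\le C_1$, and put $L=N^s-\tau I$. We split
\[
M_N:=M+\gamma S^{1/2}NS^{1/2}=(M-S)+R+S',
\]
where
\[
R=\gamma S^{1/2}(\tau I+N^a)S^{1/2},\qquad S'=S^{1/2}(I+\gamma L)S^{1/2}.
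\]
We have $R^s=\gamma\tau S\ge0$ and $|R|\le\gamma(\tau+C_1)\tr S=\Lambda\tr R$, so $R\in\cC$. Since $|L|\le2C_1$, we have $\gamma|L|\le1/8$, and $S'$ is symmetric and positive definite. Also $\tr M_N\le\tr M+\gamma C_1\tr S\le2$. Therefore
\[
M_N\in\cD\qquad\text{and}\qquad\kappa(M_N)\ge\det S'.
\]
If in addition $\tr N\ge1$, then $\tr L\ge1/2$. As $\log(1+s)\ge s-s^2$ for $|s|\le1/2$, we get
\[
\log\det(I+\gamma L)\ge\gamma\tr L-\gamma^2|L|^2\ge\frac\gamma2-4C_1^2\gamma^2=\frac\gamma4.
\]
In this case $\kappa(M_N)>\kappa^*$, and so $M_N$ is admissible.

We now show that $M$ itself is admissible, which is a contradiction. Fix $\ep\in(0,1)$. Let $\eta_1$ be given by Lemma~\ref{l:glue} for $M$ and $\ep$, and let $\eta_2$ be given by Lemma~\ref{l:step} for $S$ and $\ep/2$. Let $K$ be compact with $|K|\le\eta$, and take $\chi\in C_c(\G)$ with $\one_K\le\chi\le1$ and $\int\chi\le2\eta$. The set $V=\{\cM\chi>\eta_1\}$ is open and bounded, it contains $K$, and $\cM\one_K\le\eta_1$ outside it. Moreover $|\overline V|\le C\eta/\eta_1\le\eta_2$ if $\eta$ is small.

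Let $\psi$ be the function given by Lemma~\ref{l:step} for the compact set $\overline V$. By what we have just proved, $M+D^2_H(\gamma\psi)$ belongs to $\cD$ everywhere and is admissible at each point of $V$. By Lemma~\ref{l:glue} it has an $\ep$-correction $\ph\in C_c^\infty(V)$ for $K$ on $V$. Then $\gamma\psi+\ph$ is an $\ep$-correction of $M$ for $K$ on $\G$. Finally $|D^2_H\ph|\le\diam\cD+1$, so \eqref{e:small} gives $\|\ph\|_{C^1_H}\le\ep/2$ if $\eta$ is small. Thus $\|\gamma\psi+\ph\|_{C^1_H}\le\ep$. The smallness required of $\eta$ does not depend on $K$, so $M$ is admissible.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:corr}]
Let $t=\ep/(4m)$. By Proposition~\ref{p:adm} we can apply Lemma~\ref{l:glue} with $M=tI$, $\psi=0$ and $t$ in place of $\ep$. The resulting $\ph_0\in C_c^\infty(V)$ satisfies $|D^2_H\ph_0|\le2\Lambda+1$ and $\nabla^2_H\ph_0\ge-2tI$ everywhere, and $\Delta_H\ph_0\ge1-2mt\ge1/2$ on $K$. We take $\ph=2\ph_0$.
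\end{proof}

\section{Functions with prescribed exceptional set}

We first build h-convex functions whose sub-Laplacian at a point controls the oscillation of the gradient around that point, at all scales.

\begin{lem}\label{l:block}
There is $C_3=C_3(\G)$ such that for every $\ep\in(0,1)$ there is $\eta>0$ with the following property. For every $\chi\in C_c(\G)$ with $0\le\chi\le1$ there is $\ph\in C_c^\infty(\{\cM\chi>\eta\})$ such that $|D^2_H\ph|\le C_2$, the function $v=\ph+\ep q$ is h-convex, $\Delta_Hv\ge1$ on $\{\chi=1\}$, and
\begin{equation}\label{e:A1}
|\nabla_Hv(xw)-\nabla_Hv(x)|\le C_3\,\Delta_Hv(x)\,\|w\|\qquad\text{for all }x,w\in\G.
\end{equation}
\end{lem}

\begin{proof}
Let $L=\lceil1/\ep\rceil$. Choose $\vartheta\in(0,1/2]$ so that $C_0\vartheta$ does not exceed the threshold that Theorem~\ref{t:corr} associates with $\ep/2$, and let $\eta=\vartheta^L$. Define
\[
K_l=\{\cM\chi\ge\vartheta^l\},\qquad V_l=\{\cM\chi>\vartheta^{l+1}\}.
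\]
Then $K_l$ is compact, $V_l$ is open and $K_l\subset V_l\subset K_{l+1}$. By Lemma~\ref{l:max}, $\cM\one_{K_l}\le C_0\vartheta$ outside $V_l$. Let $\ph_l\in C_c^\infty(V_l)$ be given by Theorem~\ref{t:corr} for $K_l$ and $\ep/2$, and set
\[
\ph=\frac1L\sum_{l=0}^{L-1}\ph_l.
\]
The support condition, the bound on $D^2_H\ph$ and the h-convexity of $v$ are clear.

Fix $x$, and let $n$ be the number of $l\in\{0,\dots,L-1\}$ with $x\in K_l$. For these indices $\Delta_H\ph_l(x)\ge1$, and for the others $\Delta_H\ph_l(x)\ge-m\ep/2$. Since $m\ge2$, we obtain
\[
\Delta_Hv(x)\ge n/L+\ep.
\]
If $\chi(x)=1$, then $n=L$ and $\Delta_Hv(x)\ge1$.

If $n<L$, then $\cM\chi(x)<\vartheta^{L-n-1}$, and Lemma~\ref{l:max} gives $\cM\one_{K_l}(x)\le C_0\vartheta^{L-n-1-l}$ for $l\le L-n-1$. For the remaining $n+1$ indices $l\le L$ we use $\cM\one_{K_l}\le1$. In every case we find
\begin{align*}
\cM(|D^2_Hv|)(x)&\le\frac{C_2}L\sum_{l=1}^L\cM\one_{K_l}(x)+\sqrt m\,\ep\\
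&\le\frac{C_2(n+1+2C_0)}L+\sqrt m\,\ep\le C\,\Delta_Hv(x).
\end{align*}
Let $r=\|w\|>0$. By \eqref{e:poinc}, the average of $|\nabla_Hv-\nabla_Hv(x)|$ over $B_{x,2r}$ is at most $Cr\Delta_Hv(x)$. Now \eqref{e:A1} follows from Chebyshev's inequality and Lemma~\ref{l:lip}, applied on $B_{xw,r}\subset B_{x,2r}$ to the h-convex function $v-\lan\nabla_Hv(x),\cdot\,\ran$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}]
We begin with (3). Write $E=\bigcap_{k\ge1}U_k$, where the sets $U_k\ne\G$ are open and decreasing.

\emph{Step 1: parameters.} For $k,j\ge1$ let $\ep_{kj}=2^{-k-j}$, and let $\eta_{kj}$ be the corresponding number in Lemma~\ref{l:block}. The hypothesis on $\omega$ allows us to choose $\tau_{kj}\in(0,\ep_{kj})$ with
\begin{equation}\label{e:tau}
\min\{C_2t,\tau_{kj}\}\le\ep_{kj}\,\omega(t)\qquad\text{for all }t>0.
\end{equation}
By \eqref{e:small} and the weak type estimate for $\cM$, there is $a_{kj}\in(0,\eta_{kj}/j)$ such that, whenever $\int\chi\le a_{kj}$, the function $\ph$ given by Lemma~\ref{l:block} for $\ep_{kj}$ satisfies $\|\ph\|_{C^1_H}\le\tau_{kj}/2$.

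\emph{Step 2: covering $E$.} Fix $k$, and consider on $U_k$ the Radon measure
\[
d\nu=\big(1+d(y,U_k^c)^{-Q}\big)\,dy.
\]
Choose an open set $O$ with $E\subset O\subset U_k$ and $\nu(O)<a_{k1}$. Exhaust $O$ by increasing compact sets $F_j$ with $\nu(O\setminus\operatorname{int}F_j)<a_{k,j+1}$, and put $F_0=\emptyset$. The compact sets $F_j\setminus\operatorname{int}F_{j-1}$ cover $E$, and their $\nu$-measures are less than $a_{kj}$. Hence there are $\chi_{kj}\in C_c(U_k)$ with $0\le\chi_{kj}\le1$ such that
\[
E\subset\bigcup_j\{\chi_{kj}=1\},\qquad\int\chi_{kj}\,d\nu\le a_{kj}.
\]
For $x\notin U_k$ we then have
\begin{equation}\label{e:out}
\cM\chi_{kj}(x)\le\int\chi_{kj}(y)\,d(x,y)^{-Q}\,dy\le a_{kj}<\eta_{kj}.
\end{equation}

\emph{Step 3: a stopped sum.} Keeping $k$ fixed, we define continuous functions $g_{kj}$ by induction on $j$, starting from $g_{k0}=0$. Apply Lemma~\ref{l:block}, with $\ep_{kj}$, to
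\[
\tilde\chi_{kj}=\chi_{kj}\,\min\{1,(2-g_{k,j-1})^+\}.
\]
Call the resulting function $v_{kj}=\ph_{kj}+\ep_{kj}q$, and set $g_{kj}=g_{k,j-1}+\Delta_Hv_{kj}$. The increasing limit $g_k=\sum_j\Delta_Hv_{kj}$ has three properties.

First, $g_k\ge1$ on $E$. Indeed, if $\chi_{kj}(x)=1$, then either $g_{k,j-1}(x)>1$, or else $\tilde\chi_{kj}(x)=1$ and $\Delta_Hv_{kj}(x)\ge1$.

Second, $g_k=m2^{-k}$ outside $U_k$. Indeed, by \eqref{e:out} a point outside $U_k$ lies in the support of no $\ph_{kj}$.

Third, $g_k$ is finite everywhere. To see this, suppose that $g_{kj}(x)>2$ for some $j$. The same inequality holds on some ball $B_{x,r}$, so $\tilde\chi_{ki}$ vanishes on this ball for all $i>j$. Consequently $\cM\tilde\chi_{ki}(x)\le r^{-Q}a_{ki}\le\eta_{ki}$ for all large $i$. For such $i$ we have $\Delta_Hv_{ki}(x)=m\ep_{ki}$, which is summable.

A point outside $E$ belongs to only finitely many of the sets $U_k$. We conclude that
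\begin{equation}\label{e:iff}
\sum_{k,j}\Delta_Hv_{kj}(x)=+\infty\quad\text{if and only if}\quad x\in E.
\end{equation}

\emph{Step 4: the function.} Define
\[
u=\sum_{k,j}v_{kj}=q+\sum_{k,j}\ph_{kj}.
\]
The last series converges in the norm of $C^1_H$, so $u\in C^1_H(\G)$, and $u$ is h-convex. Each $\nabla_H\ph_{kj}$ is $C_2$-Lipschitz and has oscillation at most $\tau_{kj}$. Thus \eqref{e:tau} gives \eqref{e:mod}.

Let $x\in E$. The horizontal second differences of each $v_{kj}$ are nonnegative. By Fatou's lemma, the lower limit of the expression in \eqref{e:blow} is at least $\sum\Delta_Hv_{kj}(x)$, which is infinite by \eqref{e:iff}. This proves \eqref{e:blow} and shows that $x\in\Sigma_\infty(u)$.

Let $x\notin E$, and let $A_{kj}$ be the h-differential at $x$ of the smooth map $\nabla_Hv_{kj}$. By \eqref{e:A1} we have $|A_{kj}w|\le C_3\Delta_Hv_{kj}(x)\|w\|$. So $A=\sum A_{kj}$ is a well defined h-linear map, by \eqref{e:iff}. The quantities
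\[
\sup_{0<\|w\|<r}\frac{|\nabla_Hv_{kj}(xw)-\nabla_Hv_{kj}(x)-A_{kj}w|}{\|w\|}
\]
tend to zero as $r\to0$, and they are bounded by the summable numbers $2C_3\Delta_Hv_{kj}(x)$. By dominated convergence,
\[
\nabla_Hu(xw)=\nabla_Hu(x)+Aw+o(\|w\|).
\]
Thus $u$ is twice h-differentiable at $x$, and (3) is proved.

Every null subset of $\Omega$ is contained in a null $G_\delta$ set. Hence (1) follows from (3) and Proposition~\ref{p:ae}.

For (2), it only remains to check that $\Sigma_\infty(u)$ is a $G_\delta$ set for every h-convex $u$ on $\Omega$. Let $G_n$ be the set of points $x$ with $d(x,\Omega^c)\ge2/n$ for which some $\xi\in H_1$, $|\xi|\le n$, satisfies
\[
|u(xw)-u(x)-\lan\xi,w\ran|\le n\|w\|^2\qquad\text{whenever }\|w\|<1/n.
\]
Each $G_n$ is closed, and $\Sigma_\infty(u)=\Omega\setminus\bigcup_nG_n$.
\end{proof}

\end{document}
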